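# The topological 4–ball genus of knots is not computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The genus of a knot can be computed from a diagram. We prove that its topological 4–ball genus cannot: there is an integer $g$ for which no algorithm decides whether a knot in $S^3$ bounds a locally flat surface of genus $g$ in $B^4$. The problem remains undecidable among algebraically slice knots with one fixed Blanchfield form.

As consequences, the topological 4–ball genus cannot be approximated within a certain factor $c>1$, and, if ZFC is consistent, there is a knot whose topological 4–ball genus is not determined by ZFC.

The proof encodes a Diophantine equation in a satellite of a fixed slice knot. Signature invariants of Casson–Gordon type extract a solution from any surface of small genus, and a theorem of Cochran, Friedl and Teichner builds such a surface from a solution.

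## 1 Introduction and basic results

Let $g(K)$ be the genus of a knot $K\subset S^3$. Let $g_4(K)$ be the least genus of an oriented locally flat surface in $B^4$ with boundary $K$, and let $g_c(K)$ be the least genus of a knot concordant to $K$. Normal surface theory gives an algorithm for $g(K)$ [Sc]. The other two invariants have been determined one knot at a time, by matching an obstruction with a construction. This is how the tables of $g_c$ in [Li, Ke] and of $g_4$ in [LM] were made, and how the examples separating the three genera in [Li] and, smoothly, in [Wa] were found.

It is natural to ask whether some stock of obstructions and constructions would always suffice, that is, whether these genera are computable. Little has been known. For links, computing the smooth 4–ball Euler characteristic is NP–hard [MRST]. Agol and Ren [AR] give an algorithm that decides whether a fibered knot is strongly homotopy–ribbon in a homotopy ball. In high dimensions even unknottedness is undecidable [NW], but the proof rests on knot groups that do not occur classically. We know of no earlier undecidability result for a genus of classical knots.

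Our main result answers the question for $g_4$.

**Theorem 1.1.** *There is an integer $g_0$ such that, for each $g\ge g_0$, no algorithm decides from a diagram of $K$ whether $g_4(K)\le g$. In particular, $g_4$ is not computable.*

### Algebraically slice knots

The difficulty is already present among knots that the Blanchfield form cannot tell apart. Theorem 1.1 follows by applying the next result to a set that is not recursive.

**Theorem 1.2.** *Let $S\subset\mathbf N$ be recursively enumerable. For every sufficiently large $g$ there is a computable sequence of knots $K_a$, $a\in \mathbf N$, all having the Blanchfield form of one slice knot, such that*
$$g_4(K_a)=g\ \text{ if } a\in S,\qquad g_4(K_a)>g\ \text{ if } a\notin S.$$

The construction has three further consequences.

**Theorem 1.3.** *There is a number $c>1$ such that, for every constant $c'$, no algorithm assigns to each knot $K$ an integer $x$ with $g_4(K)\le x\le c\,g_4(K)+c'$.*

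**Theorem 1.4.** *For every consistent, recursively axiomatized extension of ZFC there is a knot $K$ with $g_4(K)>g_0$ for which the theory does not prove this inequality.*

**Theorem 1.5.** *For $g\ge g_0$, no algorithm decides whether a knot bounds a null homologous locally flat disk in the punctured manifold $\#^g(S^2\times S^2)$.*

The integer $g_0$ is large, since it grows with the size of a universal Diophantine equation. We do not settle the case $g=0$, the computability of $g_c$, or the smooth version of Theorem 1.1.

### The method

A surface $F$ bounded by $K$ determines a quotient of the Alexander module of $K$. The Blanchfield form shows that if $F$ has small genus, then this quotient is large. By tying knots of large signature into $K$ we impose two kinds of condition on the quotient:

- a given element must vanish;
- two given elements must generate the same submodule.

The second kind introduces an unknown multiplier. When the module is annihilated by $(t^2-t+1)^2$, these multipliers act as the variables of a Diophantine equation, and the quotient can be large only if the equation has a solution.

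For the converse we realize the multiplier $t^k$ by spinning one half of a slice disk $k$ times. We then add tubes until the required relations hold in the fundamental group, and not merely in the Alexander module.

Several ideas are borrowed. Genus bounds from linking forms and Casson–Gordon invariants are due to Gilmer [Gi], and their $L^2$ versions to Cha [Ch1] and to Cha, Miller and Powell [CMP]. Companions with rapidly increasing signatures are used to constrain metabolizers in [Li, Section 5], and the use of the Cheeger–Gromov bound to control the remaining terms comes from [CT]. Recovering an exponent $k$ from $t^k$ modulo a power of a polynomial is a known device in undecidability proofs. The closest instance we know is Dong's work on linear equations with monomial constraints [Do].

### References and conventions

Manifolds are oriented. Unless called smooth, 4–manifolds are topological and surfaces are locally flat; see [FQ]. For Alexander modules and surgery descriptions see [Ro], and for handle diagrams see [GS]. We write $[x,y]=xyx^{-1}y^{-1}$, and $-K$ for the reversed mirror image of $K$. Throughout,
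$$\Lambda=\mathbf Z[t^{\pm1}],\qquad f=t^2-t+1,\qquad \Omega=\Lambda/(f^2),\qquad \mathcal O=\Lambda/(f)=\mathbf Z[\zeta],$$
where $\zeta=e^{\pi i/3}$. The subscript $\mathbf Q$ denotes tensor product with $\mathbf Q$. Since $f(1)=1$, the element $1-t$ is a unit of $\Omega$.

## 2 Algebraic bounds on the 4–ball genus

Let $M(K)$ be the result of 0–surgery on $K$, and let $A(K)=H_1(M(K);\Lambda)$ be the Alexander module. The Blanchfield form $B\ell$ on $A(K)_{\mathbf Q}$ is nonsingular and hermitian, with values in $\mathbf Q(t)/\Lambda_{\mathbf Q}$. We use the same letter for an element of the commutator subgroup of the knot group and for its class in $A(K)$. Conjugation by the meridian $t$ induces multiplication by $t$, so $[x,t]$ has class $(1-t)x$.

### 2.1 Fillings

**Definition 2.1.** A *filling of genus $g$* for $K$ is a compact connected 4–manifold $W$ with $\partial W=M(K)$ such that $H_1(M(K))\to H_1(W)$ is an isomorphism and $b_2(W)=2g$.

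By duality $H_2(W)$ is free, so $b_2(W;\mathbf F_p)=2g$ for every prime $p$.

**Lemma 2.2.** *If $K$ bounds a surface of genus $g$ in $B^4$, then $K$ has a filling of genus $g$.*

*Proof.* The exterior of the surface $F$ has first homology $\mathbf Z$ and Euler characteristic $2g$. Frame $F$ so that curves on $F$ push off to null homologous curves. View $F$ as the complement of a disk in the boundary of a handlebody $V$, and attach $V\times S^1$ to the exterior along $F\times S^1$. The result has boundary $M(K)$, first homology generated by the meridian, $b_3=0$, and Euler characteristic $2g$. $\square$

### 2.2 Bounds from the Blanchfield form

Fix a filling $W$ of genus $g$. Put $A=A(K)_{\mathbf Q}$, and let $N$ be the kernel of $A\to H_1(W;\Lambda_{\mathbf Q})$. The following standard fact is the analog of Gilmer's bound for branched covers.

**Theorem 2.3.** *The module $N/(N\cap N^\perp)$ can be generated by $2g$ elements.*

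*Proof.* The module $N$ is the image under $\partial$ of $H_2(W,\partial W;\Lambda_{\mathbf Q})$. By universal coefficients, the rank of the latter is at most $b_2(W,\partial W)=2g$.

Since $H_1(W)=\mathbf Z$, the module $H_1(W;\Lambda_{\mathbf Q})$ is torsion. Suppose $x\in H_2(W,\partial W;\Lambda_{\mathbf Q})$ is torsion and $y\in A$. Then $B\ell(\partial x,y)$ is, up to sign, the linking pairing in $W$ of $x$ with the image of $y$ (compare [COT, Theorem 4.4]). Hence $\partial x\in N^\perp$. It follows that $N/(N\cap N^\perp)$ is a quotient of $H_2(W,\partial W;\Lambda_{\mathbf Q})$ modulo torsion, which is free of rank at most $2g$. $\square$

If a $\Lambda_{\mathbf Q}$–module is annihilated by $f$, its dimension will mean its dimension over $\mathbf Q(\zeta)$.

**Theorem 2.4.** *Suppose that $A$ is a free $\Omega_{\mathbf Q}$–module of rank $2m$. Suppose that $N$ contains a submodule $E$, spanned by $m$ members of a basis, with $f\cdot B\ell(E,E)=0$. Then*
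$$\dim f(A/N)\ \ge\ m-g .$$

*Proof.* Because $A$ is free, $f\cdot B\ell$ induces a nonsingular pairing on the $2m$–dimensional space $A/fA$. The image of $E$ is $m$–dimensional and pairs trivially with itself, so it equals its orthogonal complement.

Let $d=\dim f(A/N)$. The space $fA\cap N$ has dimension $2m-d$ and contains $fE$. Choose a complement $E'$ to $fE$ in it, so that $\dim E'=m-d$. Set
$$N'=E+E',\qquad V=N'/(N'\cap N'^{\perp}).$$
Since $B\ell(fA,fA)=0$, we have $B\ell(E',E')=0$ and $fN'\subset N'^\perp$. Thus $V$ is a vector space over $\mathbf Q(\zeta)$ with a nonsingular pairing, and the image of $E'$ is isotropic.

The space $E'$ injects into $V$. Indeed, if $fx\in E'$ is orthogonal to $E$, then $x\in E+fA$ by the first paragraph, so $fx\in fE\cap E'=0$. Therefore $\dim V\ge 2(m-d)$.

On the other hand, $V$ is a subquotient of $N/(N\cap N^\perp)$. Since $\Lambda_{\mathbf Q}$ is a principal ideal domain, Theorem 2.3 gives $\dim V\le 2g$. $\square$

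## 3 Signature invariants and companions

### 3.1 Basic theorems

A closed 3–manifold $M$ and a homomorphism $\phi$ from $\pi_1(M)$ to a countable group have a von Neumann invariant $\rho(M,\phi)\in\mathbf R$. If $M=\partial W$ and $\phi$ extends over $W$, then $\rho(M,\phi)$ is the $L^2$–signature of $W$ minus its ordinary signature [COT, Ch3].

**Theorem 3.1** (Cheeger–Gromov [ChG]). *For each $M$ there is a constant $C$ such that $|\rho(M,\phi)|\le C$ for all $\phi$.*

An explicit value of $C$ is given in [Ch3].

By a *character* of $K$ we will mean a $\Lambda$–homomorphism $\chi\colon A(K)\to P$, where $P$ is a finite $\Lambda$–module of prime power order. It determines a homomorphism
$$\pi_1(M(K))\to A(K)\rtimes\mathbf Z\to P\rtimes \mathbf Z,$$
whose $\rho$–invariant we denote by $\rho(K,\chi)$. The next theorem is a case of the amenable signature bounds of [CO, Ch2, CMP].

**Theorem 3.2.** *If $W$ is a filling of genus $g$ and $\chi$ extends over $H_1(W;\Lambda)$, then $|\rho(K,\chi)|\le 4g$.*

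*Proof.* The homomorphism to $\Gamma=P\rtimes\mathbf Z$ extends over $\pi_1(W)$. The ordinary signature of $W$ has absolute value at most $2g$, so it is enough to bound the second $L^2$–Betti number by $2g$.

Let $|P|$ be a power of $p$. The subgroup $\langle t\rangle$ has index $|P|$ in $\Gamma$. Hence this Betti number equals $|P|^{-1}\operatorname{rank}_\Lambda H_2(W;\mathbf Z\Gamma)$, which is at most $|P|^{-1}$ times the rank of $H_2(W;\mathbf F_p\Gamma)$ over $\mathbf F_p[t^{\pm1}]$.

The ideal of $\mathbf F_p\Gamma$ generated by the augmentation ideal of $\mathbf F_pP$ is nilpotent. The successive quotients of its powers are free over $\mathbf F_p[t^{\pm1}]$, of total rank $|P|$, and $P$ acts trivially on them. So the Betti number is at most the rank of $H_2(W;\mathbf F_p[t^{\pm1}])$. That rank is at most $b_2(W;\mathbf F_p)=2g$. $\square$

Characters are plentiful in the following sense.

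**Lemma 3.3.** *Let $H$ be a finitely generated $\Lambda$–module, $H'$ a submodule, and $x\notin H'$. Then $H/H'$ has a finite quotient module of prime power order in which $x$ is nonzero.*

*Proof.* We may assume $H'=0$. Let $\mathfrak m$ be a maximal ideal containing the annihilator of $x$. By Krull's intersection theorem, $x\notin\mathfrak m^kH$ for some $k$. The field $\Lambda/\mathfrak m$ is finite, so $H/\mathfrak m^kH$ is the required quotient. $\square$

### 3.2 Companionship results

Let $\eta_1,\dots,\eta_r$ be an unlink in the complement of $K$, with each $\eta_i$ having linking number zero with $K$. Replace a neighborhood of each $\eta_i$ by the exterior of a knot $J_i$, interchanging meridian and longitude. The resulting manifold is $S^3$, and $K$ becomes a knot $K^*$. We say that $J_i$ has been *tied in along* $\eta_i$. There is a natural isomorphism $A(K^*)\cong A(K)$ preserving Blanchfield forms, and we use it to identify characters.

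**Theorem 3.4** ([CHL, Lemma 2.3], [Ch2, Section 4], [CO, Lemma 8.7]). *If $\chi(\eta_i)$ has order $d_i$, then*
$$\rho(K^*,\chi)=\rho(K,\chi)+\sum_{i=1}^r\frac1{d_i}\sum_{k=0}^{d_i-1}\sigma_{k/d_i}(J_i),$$
*where $\sigma_x$ is the Tristram–Levine signature at $e^{2\pi i x}$.*

Let $T$ be the trefoil with nonnegative signatures. Then $\sigma_x(T)=2$ for $1/6<x<5/6$, and $\sigma_x(T)=0$ for $x$ outside $[1/6,5/6]$. If $d>1$ is a prime power, at least half of the numbers $k/d$ lie in the open interval. So the connected sum $\lambda T$ of $\lambda$ trefoils, tied in along $\eta$, contributes $\lambda\,\tau(\chi(\eta))$ to the formula. Here $\tau(x)$ depends only on the order of $x$, and
$$\tau(0)=0,\qquad 1\le\tau(x)\le2\ \text{ for } x\ne0. \tag{3.1}$$
The mirror image of $\lambda T$ contributes the negative of this amount.

Our surfaces will come from the following theorem, which rests on work of Freedman and Teichner [FT].

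**Theorem 3.5** (Cochran–Friedl–Teichner [CFT, Theorem 1.5]). *Let $L'$ be a link with slice disks $D$. Let $\eta_1,\dots,\eta_r$ be an unlink in $S^3-L'$ whose components are null homotopic in $B^4-D$. Then tying in any knots $J_i$ along the $\eta_i$ turns $L'$ into a topologically slice link.*

The theorem in [CFT] allows a string link whose closure has vanishing Milnor invariants up to a certain length. We have stated the case of a split union of knots, for which all Milnor invariants vanish. We need a version for surfaces.

**Theorem 3.6.** *Suppose that $K$ bounds a smooth connected surface $F\subset B^4$ of genus $g$, and that each $\eta_i$ is null homotopic in $B^4-F$. Then $g_4(K^*)\le g$ for all choices of the $J_i$.*

*Proof.* Choose generically immersed disks $\Delta_i\subset B^4-F$ with boundaries $\eta_i$. After adding kinks, the signed count of self-intersections of each $\Delta_i$ is zero, and so its normal bundle induces the 0–framing on $\eta_i$. Distinct disks have intersection number zero because the $\eta_i$ form an unlink. Thus the double points fall into pairs of opposite sign, the two points of a pair involving the same disks.

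Join the disks by $r-1$ arcs to form a connected set, and let $Y\subset B^4-F$ be a regular neighborhood of this set. It meets $S^3$ in a neighborhood of the $\eta_i$. Write $\partial_+Y$ for the rest of its boundary.

The manifold $Y$ is obtained from a 4–ball, containing standard disks for a 0–framed unlink, by one self-plumbing for each double point. In a handle diagram each plumbing adds a dotted circle, together with a clasp running through it [GS, Section 6.1]. Draw the two clasps of each pair along parallel arcs, so that they cancel when the dotted circles are erased. The dotted circles form an unlink $L'$. The diagram exhibits $Y$ as the exterior of the standard disks for $L'$, and the $\eta_i$ as a 0–framed unlink in $S^3-L'$ whose components are null homotopic in $Y$.

By Theorem 3.5, the link obtained from $L'$ by tying in the $J_i$ is slice. Let $Y'$ be the exterior of its slice disks. Then $\partial Y'$ is the union of $\partial_+Y$ and the exteriors of the $J_i$. Set
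$$Z=\overline{B^4-Y}\ \cup_{\partial_+Y}\ Y'.$$
The boundary of $Z$ is the 3–sphere containing $K^*$, and $K^*$ bounds $F\subset Z$.

The group $\pi_1(\overline{B^4-Y})$ is normally generated by meridians of the $\eta_i$. These lie in $\partial Z=S^3$, so the group maps trivially to $\pi_1(Z)$. The group $\pi_1(Y')$ is normally generated by meridians of $L'$, which lie in $\partial_+Y$, so it too maps trivially. Hence $Z$ is simply connected. Since $Y$ and $Y'$ have the same Euler characteristic, $Z$ has Euler characteristic one and is therefore contractible. By Freedman's theorem [FQ], $Z$ is homeomorphic to $B^4$. $\square$

## 4 Properties of linear systems

This section contains the arithmetic of the proof.

**Definition 4.1.** A *system with $n$ pairs* is a finite set $\Sigma$ of homogeneous linear equations, with coefficients in $\Lambda$, in the unknowns $e_1,e_2,u_1,v_1,\dots,u_n,v_n$.

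- A *strong solution* is a solution in $\Omega^2$ in which $e_1,e_2$ is the standard basis and $v_j=t^{k_j}u_j$ for some integers $k_j$.
- A *weak solution* is a solution in any $\Omega_{\mathbf Q}$–module such that $\Lambda u_j=\Lambda v_j$ for every $j$. Its *rank* is the dimension of the span of $fe_1,fe_2,fu_1,\dots,fu_n$.

Note that the condition $\Lambda u_j=\Lambda v_j$ is integral, although the module is rational. We will prove the following.

**Theorem 4.2.** *Let $S\subset\mathbf N$ be recursively enumerable. For every sufficiently large $n$ there is a computable sequence $\Sigma_a$ of systems with $n$ pairs such that:*

1. *every weak solution of $\Sigma_a$ has rank at most 2;*
2. *if $a\in S$, then $\Sigma_a$ has a strong solution;*
3. *if $\Sigma_a$ has a weak solution of rank 2, then $a\in S$.*

### 4.1 Multipliers

Let $h=(t^6-1)/f\in\Lambda$. Then $h(\zeta)\neq0$, and in $\Omega$ we have
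$$t^{6k}=1+khf\qquad\text{for all }k\in\mathbf Z. \tag{4.1}$$

**Lemma 4.3.** *Let $u$ and $v$ be elements of an $\Omega_{\mathbf Q}$–module with $\Lambda u=\Lambda v$.*

1. *We have $v=\theta u$ for some $\theta\in\Lambda$ with $|\theta(\zeta)|=1$.*
2. *If also $\Lambda(2v-u)=\Lambda u$, then $v-u=q\,fu$ for some $q\in\mathcal O$.*

*Proof.* If $u=0$, take $\theta=1$ and $q=0$. Otherwise the annihilator of $u$ in $\Lambda$ is $(f)$ or $(f^2)$. Write $v=\theta u$ and $u=\theta'v$. Then $\theta\theta'\equiv1 \bmod f$, so $\theta(\zeta)$ is a unit of $\mathcal O$ and has modulus one.

In case (2) the same argument gives $|2\theta(\zeta)-1|=1$. Together these force $\theta(\zeta)=1$, so $f$ divides $\theta-1$. $\square$

**Lemma 4.4.** *There is a polynomial $\Phi(a,q_1,\dots,q_l)$ over $\mathcal O$ with the following properties. If $a\in S$, then $\Phi(a,q)=0$ has a solution with all $q_i\in h(\zeta)\mathbf Z$. If it has a solution with all $q_i\in\mathcal O$, then $a\in S$.*

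*Proof.* Recursively enumerable sets are Diophantine over $\mathbf Z$ [Ma], and $\mathbf Z$ is Diophantine over every quadratic ring of integers [De]. So there is a polynomial $\Phi_0(a,\xi)$ over $\mathcal O$ that has a zero $\xi\in\mathcal O^r$ exactly when $a\in S$.

Let $\mathcal R$ be a set of representatives for the finite ring $\mathcal O/h(\zeta)\mathcal O$. Every element of $\mathcal O$ has the form $c+q+\zeta q'$ with $c\in\mathcal R$ and $q,q'\in h(\zeta)\mathbf Z$. The polynomial
$$\Phi(a,q,q')=\prod_{c\in\mathcal R^r}\Phi_0(a,\ c+q+\zeta q')$$
therefore has both properties. $\square$

### 4.2 The systems $\Sigma_a$

Write $\Phi=\sum_\mu\kappa_\mu(a)\mu$, where $\mu$ runs over all monomials in $q_1,\dots,q_l$ of degree at most $\deg\Phi$. Lift the coefficients of the polynomials $\kappa_\mu$ to $\Lambda$. For each $\mu\ne1$ fix a factorization $\mu=q_i\nu$.

To introduce a *special pair* $(u,v)$ will mean to introduce two pairs $(u,v)$ and $(\tilde u,\tilde v)$ together with the equations $\tilde u=u$ and $\tilde v=2v-u$. In a weak solution, Lemma 4.3(2) applies to each special pair. In $\Omega^2$, the choice $v=t^{6k}u$ gives $\tilde v=t^{12k}\tilde u$ by (4.1), so it is allowed in a strong solution.

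The system $\Sigma_a$ consists of the following pairs and equations.

- For each $i=1,\dots,l$ there is a special pair $(u_i,v_i)$, with the equation $u_i=e_1$.
- For each monomial $\mu$ there is a pair whose first member is called $x_\mu$ and whose second member occurs in no equation. For the constant monomial there is the equation $x_1=e_2$.
- For each $\mu=q_i\nu$ there are special pairs $(u_\mu,v_\mu)$ and $(u'_\mu,v'_\mu)$, with the equations
$$u_\mu=x_\nu,\qquad fx_\mu=v_\mu-u_\mu,\qquad u'_\mu=u_i+u_\mu,\qquad v'_\mu=v_i+v_\mu. \tag{4.2}$$
- There is one final equation,
$$\sum_\mu\kappa_\mu(a)\,fx_\mu=0. \tag{4.3}$$

The number of pairs does not depend on $a$. It can be increased at will by adding pairs $(u,v)$ with the equation $u=0$.

*Proof of Theorem 4.2.* Suppose $a\in S$, and choose integers $k_i$ with $\Phi(a,h(\zeta)k_1,\dots,h(\zeta)k_l)=0$. Put $x_\mu=\mu(hk_1,\dots,hk_l)\,e_2$. This determines the first member of every pair. In the special pair $(u_i,v_i)$, and in both special pairs belonging to $\mu=q_i\nu$, let the second member be $t^{6k_i}$ times the first. By (4.1),
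$$v_\mu-u_\mu=k_ihf\,x_\nu=fx_\mu,$$
so (4.2) holds. The element $\sum\kappa_\mu(a)\mu(hk_1,\dots,hk_l)$ of $\Lambda$ is divisible by $f$, so (4.3) holds. This proves (2).

Now consider a weak solution. By Lemma 4.3 there are $\bar q_i,\bar q_\mu,\bar q'_\mu\in\mathcal O$ with
$$v_i-u_i=\bar q_i\,fe_1,\qquad fx_\mu=\bar q_\mu\, fx_\nu,\qquad v'_\mu-u'_\mu=\bar q'_\mu\,(fe_1+fx_\nu).$$
By induction on degree, each $fx_\mu$ is a multiple of $fe_2$. Hence $f$ times any unknown lies in the span of $fe_1$ and $fe_2$, which proves (1).

If the rank is 2, then $fe_1$ and $fe_2$ are independent. Subtracting the last two equations of (4.2) gives
$$\bar q'_\mu\,(fe_1+fx_\nu)=\bar q_i\,fe_1+fx_\mu .$$
The coefficient of $fe_1$ shows that $\bar q'_\mu=\bar q_i$, and then $fx_\mu=\bar q_i\,fx_\nu$. By induction, $fx_\mu=\mu(\bar q_1,\dots,\bar q_l)\,fe_2$. Equation (4.3) now says that $\Phi(a,\bar q_1,\dots,\bar q_l)=0$. So $a\in S$ by Lemma 4.4, which proves (3). $\square$

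## 5 Construction of examples

We now convert systems into knots. The integer $s$ in the following statement is an absolute constant, defined in Section 5.1.

**Theorem 5.1.** *Fix $n$, and let $m=n+s$. There is a slice knot $K$, and an algorithm that assigns to each system $\Sigma$ with $n$ pairs a knot $K^*$ with the Blanchfield form of $K$, such that:*

1. *if $\Sigma$ has a strong solution, then $g_4(K^*)\le m-2$;*
2. *if $K^*$ has a filling of genus $g\le m$, then $\Sigma$ has a weak solution of rank at least $m-g$.*

### 5.1 An auxiliary slice knot

The purpose of the first summand of $K$ is to let us pass from equations in $\Omega^2$ to equations in a fundamental group. Write $x^{(k)}=t^kxt^{-k}$, and set
$$w(x)=(x^{(1)})^2\,(x^{(2)})^{-1}\,x^{(3)}.$$
Since $(1-t)(2t-t^2+t^3)=1-f^2$, the relation $x=[w(x),t]$ becomes $f^2x=0$ when the $x^{(k)}$ commute.

Let $\mathcal C$ be the set of words $[z_i,z_j^{(k)}]$ with $i,j\in\{1,2\}$ and $|k|\le4$. Let $r_3,\dots,r_s$ be a list of all the words
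$$c,\qquad w(z_1)^{-1}c\,w(z_1),\qquad w(z_2)^{-1}c\,w(z_2)\qquad(c\in\mathcal C),$$
and put $r_1=r_2=1$. Define
$$G_0=\langle\, t,z_1,\dots,z_s\mid z_i=[w(z_i)r_i,\,t],\ \ 1\le i\le s\,\rangle .$$
Let $\Pi$ be the quotient of $G_0$ obtained by setting $z_3=\dots=z_s=1$.

**Lemma 5.2.** *There is a surjection $\Pi\to\Omega^2\rtimes\langle t\rangle$ with central kernel that fixes $t$ and sends $z_1,z_2$ to the standard basis.*

*Proof.* The group $\Pi$ is generated by $t,z_1,z_2$. Its relations are $z_i=[w(z_i),t]$ for $i=1,2$ and $[r_i,t]=1$ for $i\ge3$. Thus each $c\in\mathcal C$ commutes with $t$, and also with $w(z_i)\,t\,w(z_i)^{-1}=z_it$ for $i=1,2$. So $\mathcal C$ is central.

Modulo $\mathcal C$, the elements $z_i^{(k)}$ and $z_j^{(k')}$ commute whenever $|k-k'|\le4$. The remaining relations are then the recurrences given by $f^2$, which has degree 4 and extreme coefficients 1. Hence the normal closure of $z_1,z_2$ is generated by the commuting elements $z_i^{(k)}$ with $0\le k\le3$. It is a $\Lambda$–module generated by $z_1,z_2$ and annihilated by $f^2$. It maps onto $\Omega^2$, so it is isomorphic to $\Omega^2$. $\square$

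**Lemma 5.3.** *There is a knot $K_0$ with a smooth slice disk $D_0$ such that $\pi_1(B^4-D_0)=G_0$. Its knot group contains a meridian $t$ and elements $z_i,y_i$ $(1\le i\le s)$ that map to $t$, $z_i$ and $1$ respectively. The $z_i$ and $y_i$ form a basis of $A(K_0)$ as a free $\Omega$–module, and $B\ell(y_i,y_j)=0$ for all $i,j$.*

*Proof.* Take an unlink $U,\delta_1,\dots,\delta_s$ with meridians $t,z_1,\dots,z_s$. The relator $z_i^{-1}[w(z_i)r_i,t]$ is the product of $z_i^{-1}$ with two conjugates of $t^{\pm1}$. We may therefore represent it by a curve $\gamma_i$ obtained by banding a meridian of $\delta_i$ to two small meridians of $U$. When $U$ is erased the bands retract, and the $\delta_i\cup\gamma_i$ form a split union of Hopf links.

Regard the $\delta_i$ as 1–handles and the $\gamma_i$ as 0–framed 2–handles. The handles cancel, so the diagram describes $B^4$. In its boundary $U$ becomes a knot $K_0$, bounding a disk $D_0$ whose complement has group $G_0$. The meridian $y_i$ of $\gamma_i$ bounds the cocore of a 2–handle, so it maps trivially to $G_0$.

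The module $A(K_0)$ is presented by the equivariant linking matrix of the surgery curves in the infinite cyclic cover of $S^3-U$. The $r_i$ are conjugates of commutators of loops that lift to this cover, so they do not contribute to the linking of the $\gamma_i$ with the $\delta_j$. Up to units, the relations are
$$f^2y_i=0,\qquad f^2z_i=\sum_jG_{ij}(t)\,y_j,$$
where $G$ is the hermitian matrix of equivariant linking numbers of the $\gamma_i$. It satisfies $G(1)=0$.

We modify the $\gamma_i$ to make $G=0$, by the method of [Le]. Add two clasps of opposite sign between $\gamma_i$ and $\gamma_j$, along arcs that are parallel except that one makes $k$ extra turns around $U$. The homotopy classes of the $\gamma_i$ are unchanged, and so is the link obtained by erasing $U$. For suitable arcs, $G_{ij}$ changes by $\pm(t^k-1)$ if $i\neq j$, and by $\pm(t^k+t^{-k}-2)$ if $i=j$. Since $G$ is hermitian and $G(1)=0$, finitely many such moves give $G=0$. Then $A(K_0)$ is free over $\Omega$ on the $z_i$ and $y_i$.

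The last assertion is Theorem 2.3 applied to the exterior of $D_0$. $\square$

### 5.2 Description of the starting knot, $K$

Let $Q$ be the knot $8_{20}$. It has Alexander polynomial $f^2$ and unknotting number one, so $A(Q)\cong\Omega$. Choose an unknotted curve $\alpha$ in the complement of $Q$ that has linking number zero with $Q$ and represents a generator of $A(Q)$.

Let $C$ be the constant of Theorem 3.1 for 0–surgery on $K_0\,\#\,n(Q\,\#\,{-Q})$. Choose positive integers $\lambda_1,\dots,\lambda_{n+1}$ with
$$\lambda_j>C+4m+2(\lambda_1+\dots+\lambda_{j-1}). \tag{5.1}$$
Let $Q_j$ be obtained from $Q$ by tying in $\lambda_jT$ along $\alpha$. The starting knot is
$$K=K_0\ \#\ (Q_1\,\#\,{-Q_1})\ \#\cdots\#\ (Q_n\,\#\,{-Q_n}).$$

The group of $K$ is the amalgamated product of the groups of the summands over a common meridian $t$. Choose $\beta_j$ in the commutator subgroup of the group of $Q_j$ so that it generates $A(Q_j)$. Put $u_j=[\beta_j,t]$, which also generates $A(Q_j)$. The exterior of $-Q_j$ is that of $Q_j$ with the opposite orientation and the same meridian. Let $v_j$ be the copy of $u_j$ in the group of $-Q_j$.

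Then $A(K)$ is a free $\Omega$–module of rank $2m$, with basis $z_i,y_i,u_j,v_j$. Different summands are orthogonal, and $B\ell(v_j,v_j)=-B\ell(u_j,u_j)$.

**Lemma 5.4.** *For any integers $k_1,\dots,k_n$, the knot $K$ has a smooth slice disk $D$ with the following property. The group $\pi_1(B^4-D)$ is the amalgamated product over $t$ of $G_0$ and the groups of the $Q_j$, and in it $y_i=1$ and $v_j=t^{k_j}u_jt^{-k_j}$.*

*Proof.* If all $k_j=0$, take the boundary connected sum of $D_0$ and the standard disks for the $Q_j\,\#\,{-Q_j}$.

Rotating the ball that contains $-Q_j$ through one full turn about its axis gives a diffeomorphism of $(S^3,K)$. It conjugates the group of $-Q_j$ by $t^{\pm1}$ and fixes the groups of the other summands. As a diffeomorphism of $S^3$ it is isotopic to the identity, so it extends over $B^4$. Apply suitable powers of these extensions to the first disk. $\square$

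### 5.3 Construction of the link $L$ and the knot $K^*$

View each equation of $\Sigma$ as a linear form $\ell$, and identify the unknowns $e_1,e_2$ with $z_1,z_2$. Let $\hat\ell$ be a word in the conjugates of $z_1,z_2,u_j,v_j$ by powers of $t$ whose class in $A(K)$ is $\ell$. The link $L\subset S^3-K$ has one component representing each of the following elements:

- $y_i$, for $1\le i\le s$;
- $z_i$, for $3\le i\le s$;
- $[\hat\ell,t]$, for each equation $\ell$ of $\Sigma$.

Crossing changes within $L$ do not alter these homotopy classes, so we may take $L$ to be an unlink. Let $K^*$ be the knot obtained from $K$ by tying in $\lambda_{n+1}T$ along every component of $L$. It has the same Blanchfield form as $K$.

This construction is effective. The knot $K$ and the loops $t,z_i,y_i,u_j,v_j$ depend only on $n$, and we fix a diagram of them. Given $\Sigma$, draw $L$ by concatenating loops, and change its crossings so that its diagram is descending. Search through Reidemeister moves on $K\cup L$ until $L$ is in standard position, and then tie in the trefoils.

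### 5.4 Building a surface from a solution

We use one standard fact [Bo]. Let $F\subset B^4$ be a smooth connected surface with meridian $t$, and let $x\in\pi_1(B^4-F)$. Adding an orientable tube to $F$ along an arc representing $x$ raises the genus by one, and changes the group of the complement by adding the relation $[x,t]=1$.

*Proof of Theorem 5.1(1).* Take a strong solution, with exponents $k_j$, and let $\bar u_j\in\Omega^2$ be the value of the unknown $u_j$. Let $D$ be the disk of Lemma 5.4 for these exponents. We add tubes of two kinds.

For $3\le i\le s$, add a tube imposing $[w(z_i)r_i,t]=1$. By the relations of $G_0$, this says $z_i=1$.

For $1\le j\le n$, choose a word $p_j$ in $t,z_1,z_2$ that represents $(1-t)^{-1}\bar u_j\in\Omega^2$. Add a tube imposing $[p_j^{-1}\beta_j,t]=1$. This says
$$u_j=[\beta_j,t]=[p_j,t].$$

The result is a smooth surface $F$ of genus $(s-2)+n=m-2$ bounded by $K$, together with a homomorphism $\Pi\to\pi_1(B^4-F)$. The elements $z_1,z_2,u_j,v_j$ of $\pi_1(B^4-F)$ are the images of
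$$z_1,\qquad z_2,\qquad [p_j,t],\qquad t^{k_j}[p_j,t]\,t^{-k_j}\ \in\ \Pi .$$
These elements of $\Pi$ project to the given solution in $\Omega^2$. Each word $\hat\ell$, evaluated on them, thus lies in the kernel of $\Pi\to\Omega^2\rtimes\langle t\rangle$. That kernel is central by Lemma 5.2, so $[\hat\ell,t]=1$.

The $y_i$, and the $z_i$ with $i\ge3$, are also trivial. Every component of $L$ is therefore null homotopic in $B^4-F$, and Theorem 3.6 gives $g_4(K^*)\le m-2$. $\square$

### 5.5 Extracting a solution from a surface

Let $W$ be a filling of $K^*$ of genus $g\le m$. Put $H=H_1(W;\Lambda)$, a finitely generated $\Lambda$–module. We use the same names for elements of $A(K^*)=A(K)$ and for their images in $H$.

**Lemma 5.5.** *In $H$, every component of $L$ is zero, and $\Lambda u_j=\Lambda v_j$ for every $j$.*

*Proof.* Let $\chi\colon H\to P$ be a homomorphism to a finite module of prime power order. The knot $K^*$ comes from $K_0\,\#\,n(Q\,\#\,{-Q})$ by two rounds of tying in companions, and we apply Theorem 3.4 to each round.

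The curve $\alpha$ in the $j$th copy of $Q$ generates the same submodule as $u_j$, so their images under $\chi$ have the same order. The same holds for $v_j$ and the corresponding curve in $-Q$, along which the mirror image of $\lambda_jT$ is tied. Theorems 3.1 and 3.2 now give
$$\Bigl|\ \lambda_{n+1}\sum_{\eta\subset L}\tau(\chi(\eta))+\sum_{j=1}^n\lambda_j\bigl(\tau(\chi(u_j))-\tau(\chi(v_j))\bigr)\Bigr|\ \le\ C+4m. \tag{5.2}$$

Suppose that some component $\eta$ of $L$ is nonzero in $H$. By Lemma 3.3 we can choose $\chi$ with $\chi(\eta)\ne0$. By (3.1), the left side of (5.2) is then at least $\lambda_{n+1}-2(\lambda_1+\dots+\lambda_n)$, contradicting (5.1). So the first sum vanishes for every $\chi$.

Next suppose that $\Lambda u_j\ne\Lambda v_j$ for some $j$, and take the largest such $j$. For $i>j$, the elements $\chi(u_i)$ and $\chi(v_i)$ generate the same submodule. They therefore have the same order, and the $i$th term of (5.2) vanishes.

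By Lemma 3.3 we can choose $\chi$ to vanish on exactly one of $u_j$ and $v_j$. The left side of (5.2) is then at least $\lambda_j-2(\lambda_1+\dots+\lambda_{j-1})$, again contradicting (5.1). $\square$

*Proof of Theorem 5.1(2).* Let $A=A(K^*)_{\mathbf Q}$, and let $N$ be the kernel of $A\to H_{\mathbf Q}$. The curve $[\hat\ell,t]$ has class $(1-t)\ell$, and $1-t$ is invertible on $A$. So Lemma 5.5 shows that $z_1,z_2,u_j,v_j$ form a weak solution of $\Sigma$ in $A/N$. The other basis elements vanish in $A/N$. Hence this solution generates $A/N$, and its rank is $\dim f(A/N)$.

By Lemma 4.3(1) there are $\theta_j\in\Lambda$ with $|\theta_j(\zeta)|=1$ and $v_j-\theta_ju_j\in N$. Let $E\subset N$ be spanned by the $y_i$ and the $v_j-\theta_ju_j$. These $m$ elements, together with the $z_i$ and $u_j$, form a basis of $A$. All Blanchfield pairings among them vanish, except possibly
$$B\ell(v_j-\theta_ju_j,\ v_j-\theta_ju_j)=\bigl(\theta_j(t)\theta_j(t^{-1})-1\bigr)\,B\ell(u_j,u_j).$$
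The first factor on the right vanishes at $\zeta$, so it is divisible by $f$. Thus $f\cdot B\ell(E,E)=0$. Theorem 2.4 now gives $\dim f(A/N)\ge m-g$. $\square$

## 6 Consequences

### 6.1 Undecidability

*Proof of Theorems 1.2 and 1.1.* Let $\Sigma_a$ be the systems of Theorem 4.2, with $n$ pairs. Let $K_a$ be the knot assigned to $\Sigma_a$ by Theorem 5.1, and put $g=m-2=n+s-2$.

Every weak solution of $\Sigma_a$ has rank at most 2. So Lemma 2.2 and Theorem 5.1(2) give $g_4(K_a)\ge g$ for all $a$.

If $a\in S$, then $\Sigma_a$ has a strong solution, and $g_4(K_a)=g$ by Theorem 5.1(1). If $a\notin S$, then every weak solution has rank at most 1. In that case $K_a$ has no filling of genus less than $g+1$, and $g_4(K_a)>g$.

Since $n$ can be any sufficiently large integer, this proves Theorem 1.2. Taking $S$ not recursive proves Theorem 1.1. $\square$

For the rest of the paper $S$ is a fixed recursively enumerable set that is not recursive.

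### 6.2 Approximation

*Proof of Theorem 1.3.* Fix $g=m-2$ as above, and put $c=1+1/(2g)$. Given $c'$, choose a positive integer $r>2c'$. Let $K_{a,r}$ be the connected sum of $r$ knots, each built from $\Sigma_a$ as in Section 5, but with the multiplicities chosen as follows.

Use one sequence $\lambda_1,\dots,\lambda_{rn+1}$ satisfying (5.1), with $rm$ in place of $m$ and with $C$ the constant for the $r$–fold sum of $K_0\,\#\,n(Q\,\#\,{-Q})$. Assign the first $rn$ terms to the $rn$ pairs, and use the last term on all $r$ copies of $L$.

The argument of Section 5.4 did not use the values of the multiplicities. So if $a\in S$, then $g_4(K_{a,r})\le rg$.

Suppose $a\notin S$, and let $W$ be a filling of $K_{a,r}$ of genus $g'\le rm$. Inequality (5.2) holds with $rn$ pairs, so the proof of Lemma 5.5 applies to all the pairs and links at once. As in Section 5.5, the module $A/N$ is generated by $r$ weak solutions of $\Sigma_a$, and Theorem 2.4 gives $\dim f(A/N)\ge rm-g'$. Each of these solutions has rank at most 1, so $g'\ge rm-r=r(g+1)$.

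Since $c\,rg+c'<r(g+1)$, an algorithm as in the statement would decide membership in $S$. $\square$

### 6.3 Independence

*Proof of Theorem 1.4.* Use the knots $K_a$ of Theorem 1.2 with $g=g_0$. If $a\in S$, then ZFC verifies this by a finite computation, and so proves $g_4(K_a)\le g_0$.

By consistency, the set of $a$ for which the given theory proves $g_4(K_a)>g_0$ is therefore contained in $\mathbf N-S$. This set is recursively enumerable, while $\mathbf N-S$ is not. Any $a\notin S$ outside it gives the required knot. $\square$

The same argument applies to any effectively listed family of computable lower bounds for $g_4$. There is a knot $K_a$ with $g_4(K_a)>g_0$ on which no bound in the family exceeds $g_0$.

### 6.4 Disks in $\#^g(S^2\times S^2)$

*Proof of Theorem 1.5.* Conway and Nagel [CN] show that a knot with Arf invariant zero and $g_4\le g$ bounds a null homologous locally flat disk in the punctured $\#^g(S^2\times S^2)$. Each $K_a$ has the Alexander polynomial of a slice knot, and so has Arf invariant zero. Thus $K_a$ bounds such a disk if $a\in S$.

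Conversely, the exterior of such a disk is a filling of genus $g$. We showed in Section 6.1 that $K_a$ has no such filling when $a\notin S$. $\square$

## References

[AR] I Agol, Q Ren, *Ribbon concordance of fibered knots and compressions of surface homeomorphisms*, arXiv:2603.10884.

[Bo] J Boyle, *Classifying 1–handles attached to knotted surfaces*, Trans. Amer. Math. Soc. 306 (1988).

[Ch1] J C Cha, *Topological minimal genus and $L^2$–signatures*, Algebr. Geom. Topol. 8 (2008).

[Ch2] J C Cha, *Amenable $L^2$–theoretic methods and knot concordance*, Int. Math. Res. Not. (2014).

[Ch3] J C Cha, *A topological approach to Cheeger–Gromov universal bounds for von Neumann $\rho$–invariants*, Comm. Pure Appl. Math. 69 (2016).

[CMP] J C Cha, A N Miller, M Powell, *Two-solvable and two-bipolar knots with large four-genera*, Math. Res. Lett. 28 (2021).

[CO] J C Cha, K Orr, *$L^2$–signatures, homology localization, and amenable groups*, Comm. Pure Appl. Math. 65 (2012).

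[ChG] J Cheeger, M Gromov, *Bounds on the von Neumann dimension of $L^2$–cohomology and the Gauss–Bonnet theorem for open manifolds*, J. Differential Geom. 21 (1985).

[CFT] T Cochran, S Friedl, P Teichner, *New constructions of slice links*, Comment. Math. Helv. 84 (2009).

[CHL] T Cochran, S Harvey, C Leidy, *Knot concordance and higher-order Blanchfield duality*, Geom. Topol. 13 (2009).

[COT] T Cochran, K Orr, P Teichner, *Knot concordance, Whitney towers and $L^2$–signatures*, Ann. of Math. 157 (2003).

[CT] T Cochran, P Teichner, *Knot concordance and von Neumann $\rho$–invariants*, Duke Math. J. 137 (2007).

[CN] A Conway, M Nagel, *Stably slice disks of links*, J. Topol. 13 (2020).

[De] J Denef, *Hilbert's tenth problem for quadratic rings*, Proc. Amer. Math. Soc. 48 (1975).

[Do] R Dong, *Linear equations with monomial constraints and decision problems in abelian-by-cyclic groups*, Proc. ACM–SIAM Symposium on Discrete Algorithms (2025).

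[FQ] M Freedman, F Quinn, *Topology of 4–manifolds*, Princeton University Press (1990).

[FT] M Freedman, P Teichner, *4–manifold topology II: Dwyer's filtration and surgery kernels*, Invent. Math. 122 (1995).

[Gi] P Gilmer, *On the slice genus of knots*, Invent. Math. 66 (1982).

[GS] R Gompf, A Stipsicz, *4–manifolds and Kirby calculus*, Amer. Math. Soc. (1999).

[Ke] M K Kearney, *The concordance genus of 11–crossing knots*, J. Knot Theory Ramifications 22 (2013).

[Le] J Levine, *A characterization of knot polynomials*, Topology 4 (1965).

[LM] L Lewark, D McCoy, *On calculating the slice genera of 11– and 12–crossing knots*, Exp. Math. 28 (2019).

[Li] C Livingston, *The concordance genus of knots*, Algebr. Geom. Topol. 4 (2004) 1–22.

[Ma] Yu Matiyasevich, *Hilbert's tenth problem*, MIT Press (1993).

[MRST] A de Mesmay, Y Rieck, E Sedgwick, M Tancer, *The unbearable hardness of unknotting*, Adv. Math. 381 (2021).

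[NW] A Nabutovsky, S Weinberger, *Algorithmic unsolvability of the triviality problem for multidimensional knots*, Comment. Math. Helv. 71 (1996).

[Ro] D Rolfsen, *Knots and links*, Publish or Perish (1976).

[Sc] H Schubert, *Bestimmung der Primfaktorzerlegung von Verkettungen*, Math. Z. 76 (1961).

[Wa] B Wang, *A note on realizing triples of slice, concordance and Seifert genera*, arXiv:2610.11849.
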